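\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Pb}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\pf}{\noindent\textit{Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{Robust global attractors in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq3$, we construct non-empty open sets of holomorphic endomorphisms of $\Pb^k$ for which Lebesgue almost every orbit equidistributes towards a single saddle measure of positive entropy. The support of this measure is an attractor whose basin has full measure.
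\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\Pb^k$ of algebraic degree $d\geq2$. We are interested in the orbit of a point chosen at random for the Lebesgue measure. Following Bonifant, Dabija and Milnor \cite{BDM}, a compact set $A=f(A)$ containing a dense orbit is an \textit{attractor} if $\dist(f^n(p),A)\to0$ for a set of points $p$ of positive measure. It is a \textit{global attractor} if this set has full measure. Similarly, an invariant probability measure is \textit{physical} if it is the limit of the empirical measures $\frac1n\sum_{i<n}\delta_{f^i(p)}$ for a set of $p$ of positive measure.

Attracting cycles are examples, and they survive perturbation. There are also chaotic examples, such as Latt\`es maps and the non-algebraic attractors of \cite{JW} and \cite{Ro}. Taflin \cite{T1} proved that an invariant elliptic curve in $\Pb^2$ with negative transverse exponent is an attractor, and the experiments of \cite{BDM} suggest that it can be global. All these examples rely on an algebraic structure which a general perturbation destroys.

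Can a chaotic attractor govern the typical orbit of \emph{every} map in an open set? In dimension one, Rees \cite{Re} found a set of such maps of positive measure, but the conjectured density of hyperbolicity forbids an open set. In higher dimension, trapping regions persist and carry natural measures of positive entropy \cite{Di}, \cite{DT}, and several non-hyperbolic phenomena are robust \cite{Buz}, \cite{Du}, \cite{T2}. These results do not describe Lebesgue typical orbits. To our knowledge, the literature contains no open set of endomorphisms with a physical measure other than an attracting cycle. We answer the question for $k\geq3$.

\begin{theorem}\label{th main}
Let $k\geq3$ and let $d$ be a sufficiently large multiple of $5$. In the space of all endomorphisms of $\Pb^k$ of degree $d$, there is a non-empty open set $\Omega$ such that every $f\in\Omega$ has an ergodic probability measure $\nu$ with the following properties.
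\begin{enumerate}
\item[i)] For Lebesgue almost every $p\in\Pb^k$,
$$\frac1n\sum_{i<n}\delta_{f^i(p)}\longrightarrow\nu\qquad\text{and}\qquad\dist(f^n(p),\supp\nu)\longrightarrow0.$$
Hence $\nu$ is the only physical measure, and $\supp\nu$ is a global attractor.
\item[ii)] The Lyapunov exponents $\chi_1\geq\dots\geq\chi_k$ of $\nu$ satisfy $\chi_1\geq0.49\log d$ and $\chi_2<0$. Its entropy is at least $0.98\log d$.
\end{enumerate}
\end{theorem}

Our maps send a tube $U$ around a line into a thin neighbourhood of a very long rational curve contained in $U$. This curve folds over the line about $2d$ times, and no parameter may be excluded to control the orbits of the folds. Instead, we arrange that $f$ expands the area of a cone field of complex $2$-planes, even at the folds. This does not yet give the sign of $\chi_2$. The main step is the estimate
$$\Leb\{p\in U\,|\,\|D_pf^n\|<d^{0.49n}\}\leq2^{-n},$$
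proved in a sharper form in Proposition \ref{prop growth}. We obtain it by pulling back holomorphic covector fields along strongly contracted plaques. A plurisubharmonic estimate controls their oscillation, so no regularity of a stable foliation is needed.

Several tools are borrowed. Uniform transversality by means of peak sections is due to Donaldson \cite{Do}. Area expansion along a dominated plane field and robust non-uniform hyperbolicity are familiar in smooth dynamics, see \cite{BV} and \cite{Vi}. Controlling derivatives by summing over preimages is an idea used by Tsujii \cite{Ts} and by Andersson, Carrasco and Saghin \cite{ACS}, for maps without critical points. Hyperbolic times are used as in \cite{ABV}, and the treatment of stable manifolds by holomorphic motions comes from \cite{T1}.

Throughout, $k\geq3$ is fixed, $d=5m$ is large, and
$$M=\sqrt d,\qquad\gamma=\frac1{100k},\qquad a=\frac\gamma{1000},\qquad c=M^{-\gamma},\qquad r=\sqrt c.$$
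The constants denoted by $C$, or implicit in $O$, $\lesssim$ and $\asymp$, depend only on $k$. Those denoted by $C_d$ may also depend on $d$.

\section{Polynomials of large degree}

Let $S$ be the unit sphere of $\C^2$. For $X=(X_0,X_1)$, put $X^\perp=(-\overline X_1,\overline X_0)$. We often identify $X\in S$ with its class in $\Pb^1$. On $\Pb^1$ we use the normalized area and the distance given by $\cos\dist(X,p)=|\langle X,p\rangle|$. Thus
\begin{equation}\label{eq peak}
|\langle X,p\rangle|^n\leq\exp(-n\dist(X,p)^2/2).
\end{equation}
In this section, a \textit{polynomial} is a homogeneous polynomial $\sigma$ on $\C^2$ of degree at most $2d$, with scalar or vector values. It is \textit{bounded} if $|\sigma|\lesssim1$ on $S$. For $X\in S$, put
$$\sigma_X(t)=\sigma(X+tX^\perp/M),$$
and let $\sigma'(X)$, $\sigma''(X)$ be the derivatives of $\sigma_X$ at $0$. We use three elementary facts.

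First, a bounded $\sigma$ satisfies $|\sigma_X(t)|\lesssim e^{|t|^2}$. By Cauchy's estimates, $\sigma,\sigma',\sigma''$ are then bounded, and they are $O(M)$-Lipschitz along the circles $X\cos\theta+X^\perp\sin\theta$, which lift the geodesics of $\Pb^1$.

Second, if $\sigma$ and $\tau$ have degrees $i$ and $j$, then $i\sigma\tau'-j\tau\sigma'$ is $1/M$ times their Jacobian. So it is a polynomial of degree $i+j-2$.

Third, call a bounded scalar $\sigma$ \textit{transverse} if $|\sigma|+|\sigma'|\gtrsim1$ on $S$. By Rouch\'e's theorem, its zeros are then simple, their mutual distances are $\gtrsim1/M$, and
\begin{equation}\label{eq transverse}
|\sigma(X)|\asymp\min\big(1,M\dist(X,\{\sigma=0\})\big).
\end{equation}

\begin{lemma}\label{le approx}
Let $\sigma$ be a bounded polynomial of degree $n\geq d$ and let $j\in\{0,3\}$. Let $g=O(1)$ be an $L$-Lipschitz function on $S$, $L\geq1$, with $g(e^{i\theta}X)=e^{-ij\theta}g(X)$. Then some polynomial of degree $n-j$ equals $g\sigma+O(L/M)$ on $S$.
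\end{lemma}
\pf For the normalized measure on $S$, we have $\sigma(X)=(n+1)\int\langle X,p\rangle^n\sigma(p)\,dp$. Consider the polynomial $(n+1)\int\langle X,p\rangle^{n-j}g(p)\sigma(p)\,dp$. Neither integrand depends on the phase of $p$, so we may take $\langle X,p\rangle\geq0$. Then $|g(p)-\langle X,p\rangle^jg(X)|\lesssim L\dist(X,p)$, and \eqref{eq peak} gives the result.
\epf

The next lemma is a transversality statement of Donaldson's type. We include a probabilistic proof.

\begin{lemma}\label{le local}
There are bounded $\C^2$-valued polynomials $P$ and $b$, of degrees $m$ and $m+2$, such that $J=\det(P,P')$ and $P_0^5-P_1^5$ are transverse, and such that $|P|\gtrsim1$ and $|J|+|\det(P,b)|\gtrsim1$ on $S$.
\end{lemma}
\pf Note that $J'=\det(P,P'')$. Let $\Sigma\subset\C^8$ be the set of jets $(P,P',P'',b)$ satisfying one of the conditions
$$P=0,\quad J=J'=0,\quad J=\det(P,b)=0,\quad P_0^5-P_1^5=(P_0^5-P_1^5)'=0.$$
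It is algebraic of codimension $2$, and the distance from the jet at $X$ to $\Sigma$ does not depend on the phase of $X$. By compactness, it suffices to find bounded $P,b$ for which this distance is everywhere $\gtrsim1$.

Let $p$ run over a maximal $1/M$-separated subset of $\Pb^1$, and put
$$P=\sum_p\sum_{i=0}^2a_{p,i}\langle X,p\rangle^{m-i}\big(M\langle X,p^\perp\rangle\big)^i,\qquad b=\sum_pa_{p,3}\langle X,p\rangle^{m+2},$$
where the $a_{p,i}$ are independent and uniform in the unit ball of $\C^2$. By \eqref{eq peak}, the jets of the terms of index $p$ are $O(e^{-M\dist(X,p)})$. So $P$ and $b$ are bounded.

Let $\epsilon>0$ be a small constant. On the disk $B(p,1/M)$, keep only the terms whose index is within $2|\log\epsilon|/M$ of $p$. This changes the jet by at most $\epsilon$. Let $E_p$ be the event that the truncated jet is within $2\epsilon$ of $\Sigma$ somewhere on this disk. At a given point of the disk, the jet is an affine function of $(a_{p,0},\dots,a_{p,3})$, whose linear part is triangular with diagonal entries of modulus $\gtrsim1$. So it is within $3\epsilon$ of $\Sigma$ with probability $O(\epsilon^4)$. By the Lipschitz bound it is enough to test $O(\epsilon^{-2})$ points, and $E_p$ has probability $O(\epsilon^2)$.

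Each $E_p$ is independent of the family of all but $O(\log^2\epsilon)$ of the others. Since $\epsilon^2\log^2\epsilon$ is small, the Lov\'asz local lemma \cite{AS} shows that, with positive probability, no $E_p$ occurs.
\epf

Write the points of $\C^{k+1}$ as $(X,Y)\in\C^2\times\C^{k-1}$, and a polynomial with values in $\C^{k+1}$ as $H=(H^h,H^v)$. Put
$$w_1=X_0^3+X_1^3,\qquad w_2=X_0^2X_1,\qquad\eta_X(Y)=\overline{w_1(X)}\,Y_1+\overline{w_2(X)}\,Y_2.$$
For $X\neq0$, the linear form $\eta_X$ is non-zero. Let $\omega_X=dX_0\wedge dX_1\wedge\eta_X(dY)$. Let $\mathbb F$ be the manifold of pairs formed by a point of $\Pb^k$ and a complex tangent direction, with a fixed Riemannian metric. Its real dimension is $4k-2$.

\begin{proposition}\label{prop curve}
There are bounded $\C^{k+1}$-valued polynomials $H$ and $Z$, of degrees $d$ and $d+2$, such that
\begin{enumerate}
\item[i)] $|H^h|\gtrsim1$ and $|H^v|\leq|H^h|/5$ on $S$,
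\item[ii)] $|\omega_{H^h}(H,H',Z)|\gtrsim1$ on $S$,
\item[iii)] the difference $Q$ of the two components of $H^h$ is transverse,
\item[iv)] if $\widehat H:\Pb^1\to\mathbb F$ is the tangent lift of the curve $[H]$, the preimage by $\widehat H$ of any ball of radius $c$ has area $O(c^{4k-2})$.
\end{enumerate}
\end{proposition}
By ii), the curve $[H]$ is immersed and $\widehat H$ is $O(M)$-Lipschitz.
\medskip

\pf We first obtain i)--iii) in $\C^4\subset\C^{k+1}$. Let
$$\psi(u,v)=(u^5,\ v^5,\ u^4v+uv^4,\ 0).$$
Up to constants, the $2\times2$ minors of $(\psi_u,\psi_v)$ in the first three coordinates are $u^4v^4$, $u^8+4u^5v^3$ and $v^8+4u^3v^5$. Modulo these, $u^{15}\equiv-4u^{12}v^3\equiv16u^9v^6\equiv0$, and likewise $v^{15}\equiv0$. So we can choose the first three components of a polynomial $V$ of degree $7$ in such a way that the minor of $(\psi_u,\psi_v,V)$ in the coordinates $X_0,X_1,Y_1$ is $u^{15}+v^{15}$. With $u^6v/25$ as fourth component, the minor in $X_0,X_1,Y_2$ is $u^{10}v^5$. Therefore,
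\begin{equation}\label{eq model}
\omega_{\psi^h}(\psi_u,\psi_v,V)=|w_1(\psi^h)|^2+|w_2(\psi^h)|^2>0\quad\text{for }(u,v)\neq0.
\end{equation}

Let $P,b,J$ be as in Lemma \ref{le local}, and let $\beta=\det(P,b)$. We look for bounded polynomials $A,B$, of degrees $d,d+2$, such that
\begin{equation}\label{eq division}
JB-\beta A'+5\det(P',b)A=V(P).
\end{equation}
At each zero $q$ of $J$, we have $|\beta(q)|\gtrsim1$ and $|J'(q)|\gtrsim1$. Put
$$A(X)=-\sum_{J(q)=0}\frac{V(P(q))}{\beta(q)J'(q)^2}\cdot\frac{J(X)^2\langle X,q\rangle^{m+5}}{M\langle X,q^\perp\rangle}.$$
As $\deg J=2m-2$, this is a polynomial of degree $5m$. It is bounded by \eqref{eq peak}, \eqref{eq transverse} and the separation of the zeros. It satisfies $A(q)=0$ and $\beta(q)A'(q)=-V(P(q))$. Hence
$$V(P)+\beta A'-5\det(P',b)A=V(P)+b_1(P_0A'-5AP_0')-b_0(P_1A'-5AP_1')$$
is a bounded polynomial of degree $7m$ which vanishes at the zeros of $J$. Its quotient $B$ by $J$ is bounded by \eqref{eq transverse}, and \eqref{eq division} holds.

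Now set $H=\psi(P)+\epsilon A$ and $Z=D\psi(P)b+\epsilon B$. Euler's identity gives $5H=D\psi(P)P+5\epsilon A$, so \eqref{eq division} yields
$$5H\wedge H'\wedge Z=\epsilon\,(\psi_u\wedge\psi_v\wedge V)(P)+O(\epsilon^2).$$
For a small constant $\epsilon$, we get $|H^h|\gtrsim1$, iii), and, by \eqref{eq model}, ii). Multiplying $H^v$ and $Z^v$ by a small constant, we also get $|H^v|\leq|H^h|/10$.

It remains to obtain iv). Let $N=\lfloor M^{1/4}\rfloor$, and let $G_1,\dots,G_N$ be independent matrices, uniform in a small fixed ball around the identity of $\C^{k+1}$. The function $|X_0|^2$ is uniformly distributed on $[0,1]$. Use it to cut $\Pb^1$ into $N$ bands of equal area. Define $G(X)=G_i$ on the $i$-th band, except on a strip of area $N^{-2}$ where $G$ interpolates linearly to $G_{i+1}$. Then $G$ is $O(M^{1/2})$-Lipschitz. Lemma \ref{le approx} and Cauchy's estimates give polynomials $\widetilde H,\widetilde Z$ with
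$$(\widetilde H,\widetilde H',\widetilde Z)=(GH,GH',GZ)+O(M^{-1/2}).$$
They satisfy i)--iii) if the ball of matrices is small enough.

Let $\mathcal B\subset\mathbb F$ be a ball of radius $3c$. Since the linear group acts transitively on $\mathbb F$, the probability that $G_i\widehat H(X)\in\mathcal B$ is $O(c^{4k-2})$, uniformly in $X$. The areas of the sets of such $X$ in the different bands are independent variables with values in $[0,1/N]$. By Hoeffding's inequality, their sum exceeds its mean by $c^{4k}$ with probability at most $\exp(-2Nc^{8k})$, and $Nc^{8k}\geq M^{1/10}$. So we can choose the $G_i$ such that this sum is $O(c^{4k-2})$ for all balls $\mathcal B$ centered on a maximal $c$-separated set. The strips have total area at most $1/N\leq c^{4k}$, and $M^{-1/2}=o(c)$. Hence $\widetilde H$ satisfies iv).
\epf

\section{An open set of endomorphisms}

Let $U_R=\{[X:Y]\in\Pb^k\,|\,|Y|<R|X|\}$. We call $[X]\in\Pb^1$ the \textit{base} of $[X:Y]$. For $X\in S$, consider the chart and the projection
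$$\Theta_X(x,y)=[X+xX^\perp:y],\qquad\pi_X(x,y)=(x,\eta_X(y)).$$
Tangent vectors at a point $\Theta_X(0,y)$ are written and measured in the chart $\Theta_X$. This defines a smooth Hermitian metric on each $U_R$. It also defines, up to factors of modulus one, the forms $dx$ and $\alpha=dx\wedge\eta_X(dy)$.

Lemma \ref{le approx} gives polynomials $Z_1,Z_2$ of degree $d-1$ with $Z_i=\overline{w_i}\,Z+O(1/M)$ on $S$. Put $\widetilde Y=rY$, $T=(\widetilde Y_i^d)_{1\leq i\leq k-1}$ and $\lambda(T)=(\sum3^iT_i)\,(1,1)\in\C^2$. Define
$$F(X,Y)=H(X)+c\,Z_1(X)Y_1+c\,Z_2(X)Y_2+\big(\lambda(T),\kappa T/r\big),$$
where $\kappa>0$ is a small constant, depending only on $k$, fixed in Lemma \ref{le entrance}. The last term is exponentially small on $U_{10}$. In the coordinates $(X,\widetilde Y)$, the map $F$ reads
\begin{equation}\label{eq global}
(X,\widetilde Y)\mapsto\big(H^h(X)+\lambda(T),\ \kappa T\big)+O\big(r\max(|X|,|\widetilde Y|_\infty)^d\big).
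\end{equation}
So $F$ vanishes only at the origin, and defines an endomorphism $f$ of degree $d$. If $|X|=1$ and $|\widetilde Y|_\infty\leq1/2$, then $F=H+O(r)$. Hence
\begin{equation}\label{eq trap}
f(\mathcal V)\subset U_{1/4},\qquad\text{where }\mathcal V=\{|\widetilde Y|_\infty\leq|X|/2\}\supset U_{10}.
\end{equation}

For $X\in S$ and $X'\in S$ close to $[H^h(X)]$, the map
$$\Phi(t,s)=\Theta_{X'}^{-1}\big[H_X(t)+sZ_X(t)\big]$$
is holomorphic and $O(1)$ on a bidisk of fixed size. By Proposition \ref{prop curve} ii), the Jacobian of $\pi_{X'}\circ\Phi$ at $0$ has modulus $\gtrsim1$. Fix a small $\delta>0$, depending only on $k$, with the following property. If $\dist(X',[H^h(X)])\leq\delta$ and $|t|,|s|\leq2\delta$, then these estimates hold, the first coordinate of $\Phi$ has modulus at most $1/2$, and $D_0(\pi_{X'}\Phi)^{-1}D_{(t,s)}(\pi_{X'}\Phi)$ is within $1/4$ of the identity. By the choice of $Z_1$ and $Z_2$,
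\begin{equation}\label{eq normal}
\Theta_{X'}^{-1}\circ f\circ\Theta_X(t/M,y)=\Phi\big(t,c\,\eta_X(y)\big)+O(c/M)\quad\text{for }|t|\leq2\delta,\ |y|\leq10.
\end{equation}

Once $d$ is fixed, \eqref{eq global}, \eqref{eq trap} and \eqref{eq normal} persist, with doubled constants, under all small enough perturbations of the coefficients of $F$. \emph{We let $\Omega$ be such an open neighbourhood. From now on, $f$ is any element of $\Omega$.}

By \eqref{eq normal} and Cauchy's estimates, at a point $p\in U_5$ with base $X$,
\begin{equation}\label{eq derivative}
D_pf(x,y)=Mx\,V_1+c\,\eta_X(y)V_2+O(c|y|/M),
\end{equation}
where $|V_1|,|V_2|\lesssim1$ and $|\alpha(V_1,V_2)|\gtrsim1$. Moreover, $(f(p),\C V_1)$ is within $O(c)$ of $\widehat H(X)$. In particular,
\begin{equation}\label{eq upper}
\|D_pf\|\asymp M,\qquad\|\textstyle\bigwedge^2D_pf\|\lesssim Mc.
\end{equation}

\begin{lemma}\label{le entrance}
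Lebesgue almost every orbit in $\Pb^k$ enters $U_1$.
\end{lemma}
\pf Consider an orbit which avoids $\mathcal V$, and normalize its points by $|\widetilde Y|_\infty=1$. Since the next point is outside $\mathcal V$, \eqref{eq global} gives first $|X|^d\lesssim1$ and then
$$|H^h(X)+\lambda(T)|\leq3\kappa.$$
The next value of $\widetilde Y$ is $T+O(r)$. So if $|\widetilde Y_i|\leq9/10$ at some time, then $\widetilde Y_i=O(r)$ at all later times. Hence there is a non-empty set of indices $I$ such that, from some time on,
\begin{equation}\label{eq regime}
|T_i|\geq4/5\ \text{ for }i\in I,\qquad\widetilde Y_i=O(r)\ \text{ for }i\notin I.
\end{equation}
Preimages of null sets are null. It is thus enough to show that the set $\mathcal K_I$ of points whose whole orbit avoids $\mathcal V$ and satisfies \eqref{eq regime} is null.

On $\mathcal K_I$, we have $|\lambda(T)|\geq1$. So $|X|^d\asymp1$ and $|Q(X/|X|)|\lesssim\kappa$, with constants independent of $\kappa$. As $Q$ is transverse, we can fix $\kappa$ so small that this forces $|\det(H^h,(H^h)')|\gtrsim1$ at $X/|X|$.

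Choose $i_0\in I$ and use the chart $\widetilde Y_{i_0}=1$, with coordinates
$$\zeta=\big(X,(\widetilde Y_i)_{i\in I\setminus\{i_0\}}\big)\in\C^j,\qquad\zeta'=(\widetilde Y_i)_{i\notin I},\qquad j=|I|+1\geq2.$$
At a point of $\mathcal K_I$, write an increment of $\zeta$ as $v=(v_1X+v_2X^\perp,v_3)$ and put $\|v\|=d|v_1|+M|v_2|+d|v_3|$. On the neighbourhood $\{\|v\|\leq1,\ |v'|\leq1/2\}$, \eqref{eq global} reads $f=(\Pi(\zeta),0)+O(r)$. Here $\Pi$ is a fixed invertible affine function of $(H^h(X),(T_i)_{i\in I\setminus\{i_0\}})$, so $|D\Pi(v)|\asymp\|v\|$ at our point. By Cauchy's estimates,
$$Df(v,v')=(D\Pi(v),0)+O\big(r(\|v\|+|v'|)\big).$$
Therefore $Df$ preserves the cone $|v'|\leq|v|$ along $\mathcal K_I$, and its complex Jacobian on $j$-planes in this cone has modulus $\gtrsim d^{j-1}M$.

The image by $f^n$ of a linear subspace $\{\zeta'=\text{const}\}$ has volume $O(d^{jn})$, counted with multiplicity. So its intersection with $\mathcal K_I$ has measure at most $d^{jn}(C/d^{2j-1})^n$, which tends to $0$. Fubini's theorem concludes.
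\epf

\section{Growth of the derivative}

\begin{proposition}\label{prop growth}
For every $n\geq1$,
$$\Leb\{p\in U_1\,|\,\|D_pf^n\|<M^{(1-5a)n}\}\leq(CM^{-a^2})^n.$$
\end{proposition}

For $X\in S$, write $y=z+u$ with $z\in\ker\eta_X$ and $u\perp\ker\eta_X$. A \textit{plaque} is the image by some $\Theta_X$ of a holomorphic graph $x=x(z)$, $u=u(z)$ over $\{|z|<2\}$, such that $|x(z)|\leq M^{-1/2}$ and $|u(z)-u_0|\leq M^{-1/2}$ for some $|u_0|\leq1$. Plaques have codimension $2$ and lie in $U_3$.

\begin{lemma}\label{le plaque}
Let $L$ be a plaque, and let $p\in U_1\cap f^{-1}(L)$ have base $X$. There is a plaque $L'$ such that $f(L')$ has diameter $O(c/M)$ and lies in $L\cap\{|z|\leq1/2\}$. It contains every point of $U_1\cap f^{-1}(L)$ whose base is within $\delta/2M$ of $X$, and the bases of its points are within $O(c/M^2)$ of $X$.
\end{lemma}
\pf Let $\Theta_{X'}$ be the chart of $L$. Over $|z|\leq1$, $L$ is the zero set of a map to $\C^2$ with derivative $\pi_{X'}+O(M^{-1/2})$. Compose this map with \eqref{eq normal}, whose values have $|z|\leq1/2$ by \eqref{eq trap}. In the source, use the variables $t$, $s=c\,\eta_X(y)$ and $z$, on the domain $|t|\leq\delta$, $|u|\leq2$, $|z|<2$.

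We get a map $g(t,s,z)$ which vanishes at the point $(0,s_0,z_0)$ corresponding to $p$, and which varies by $O(c/M)$ with $z$. After multiplication by a bounded invertible matrix, its derivative in $(t,s)$ is within $1/2$ of the identity. So for each $z$ it has exactly one zero, which is $(0,s_0)+O(c/M)$. These zeros form a graph with $x=O(c/M^2)$ and $u=u_0+O(1/M)$. This graph is $L'$.
\epf

Choose a maximal $\delta/2M$-separated set of bases of points of $U_1\cap f^{-1}(L)$. We call the corresponding plaques $L'$ the \textit{children} of $L$. They cover $U_1\cap f^{-1}(L)$.

Fix a plaque $L_0$ and consider the tree of its descendants. Along $L_0$, let $\xi$ be the covector field $dx$ of its chart. Along each child, let $\xi$ be the pull-back by $f$ of the field of the parent. These are holomorphic sections of $T^*\Pb^k$ along the plaques.

Suppose that a covector $\xi$ at $f(p)$ has norm at most $M^{-1/2}|\xi|$ on $\ker\alpha$. Then $|\xi(V_1)|+|\xi(V_2)|\gtrsim|\xi|$, and \eqref{eq derivative} gives
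\begin{equation}\label{eq covector}
c|\xi|\lesssim|f^*\xi|\lesssim M|\xi|.
\end{equation}
Moreover, $f^*\xi$ is $O(c|\xi|/M)$ on $\ker\alpha$, so it satisfies the same assumption. Hence \eqref{eq covector} holds throughout the tree. Put
$$N(L)=\log\sup_L|\xi|-\log\sup_{L\cap\{|z|\leq1/2\}}|\xi|\geq0.$$
If $L'$ is a child of $L$, then $\sup_{L'}|\xi|\leq CMe^{-N(L)}\sup_L|\xi|$. Comparing with the lower bound in \eqref{eq covector}, we obtain along every branch $L_0,\dots,L_n$
\begin{equation}\label{eq budget}
\sum_{i<n}N(L_i)\leq2n\log M.
\end{equation}
The next lemma shows that $\xi$ is nearly constant on most small balls when $N(L)$ is moderate.

\begin{lemma}\label{le psh}
Let $\xi\not\equiv0$ be a holomorphic map from the ball $B_2\subset\C^{k-2}$ to $\C^k$, with $\sup_{B_2}|\xi|\leq e^N\sup_{B_{1/2}}|\xi|$ and $N\geq1$. The set of $z\in B_1$ such that $\sup_{B(z,r)}|\xi|>2|\xi(z)|$ has measure $O(N\sqrt r)$.
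\end{lemma}
\pf The function $\phi=\log(|\xi|/\sup|\xi|)\leq0$ is plurisubharmonic, and $\sup_{B_{1/2}}\phi\geq-N$. So $\int_{B_{3/2}}|\phi|\lesssim N$. Let $\overline\phi(z)\geq\phi(z)$ be its mean on $B(z,\sqrt r)$. The submean inequality on balls of radius $r+\sqrt r$ gives
$$\sup_{B(z,r)}\phi-\phi(z)\leq\overline\phi(z)-\phi(z)+C\sqrt r\,|\overline\phi(z)|.$$
Let $\chi\geq0$ be a fixed smooth function, equal to $1$ on $B_1$ and supported in $B_{5/4}$. Then $\int\chi(\overline\phi-\phi)=\int(\overline\chi-\chi)\phi\lesssim N\sqrt r$. We conclude by Markov's inequality.
\epf

Call a child $L'$ of $L$ \textit{bad} if $N(L)\leq\log^2M$ and $|\xi(p)|<M^{1-2a}|\xi(f(p))|$ at some point $p$ of $L'$.

\begin{lemma}\label{le count}
A plaque $L$ of the tree has $O(M^2c^2)$ children, and at most $M^{2-a}c^2$ of them are bad.
\end{lemma}
\pf To the child constructed from $p$, attach the element $(f(p),\C V_1)$ of $\mathbb F$. The disks of radius $c/M$ around the chosen bases are disjoint, and $\widehat H$ sends each of them within $O(c)$ of the attached element. By Proposition \ref{prop curve} iv), the number of children attached to elements of a set $\mathcal T\subset\mathbb F$ is therefore
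\begin{equation}\label{eq count}
\lesssim M^2c^{-2}\Leb\{\tau\in\mathbb F\,|\,\dist(\tau,\mathcal T)\leq Cc\}.
\end{equation}
For the set of all directions over $L\cap\{|z|\leq1/2\}$, this volume is $O(c^4)$. This proves the first assertion.

Assume that $N(L)\leq\log^2M$. We work in the chart of $L$, whose Euclidean norm is comparable to ours. Cover $\{|z|\leq1/2\}$ by $O(c^{4-2k})$ cubes of a grid of side $c$. Each cube contributes at most $O(c^{2k})$ to the volume in \eqref{eq count}. By Lemma \ref{le psh}, the cubes contained in the exceptional set of that lemma contribute $O(c^4\,c^{1/4}\log^2M)$ in total.

Any other cube contains a point $z_0$ with $\sup_{B(z_0,r)}|\xi|\leq2|\xi_0|$, where $\xi_0=\xi(z_0)$. By Cauchy's estimates, $\xi=\xi_0+O(\sqrt c\,|\xi_0|)$ within $O(c)$ of this cube. Consider a child attached over the cube, and suppose that $|\xi_0(V_1)|\geq M^{-a}|\xi_0||V_1|$. The direction of $V_1$ varies by $O(c)$ on the child, and $\sqrt c=o(M^{-a})$. So \eqref{eq derivative} gives $|f^*\xi|\gtrsim M^{1-a}|\xi|$ at all its points, and it is not bad. The remaining directions contribute $O(c^{2k}M^{-2a})$ for each cube.

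By \eqref{eq count}, the number of bad children is $\lesssim M^2c^2(c^{1/4}\log^2M+M^{-2a})$. Since $c^{1/4}=M^{-250a}$, the lemma follows.
\epf

\noindent\textit{Proof of Proposition \ref{prop growth}}. Let $\mathcal E_n$ be the set to be estimated. Consider a branch $L_0,\dots,L_n$ with fewer than $an$ bad steps. By \eqref{eq budget}, at most $2n/\log M\leq an/2$ steps have $N(L_i)>\log^2M$. Each step of these two kinds multiplies $|\xi|$ by at least $1/M$, by \eqref{eq covector}. Every other step multiplies it by at least $M^{1-2a}$. So $\|Df^n\|\geq M^{(1-5a)n}$ on $L_n$. By Lemma \ref{le count}, $\mathcal E_n\cap f^{-n}(L_0)$ is thus covered by at most
$$2^n(CM^2c^2)^nM^{-a^2n}$$
plaques, each of volume $O(1)$.

Cover $U_{1/4}$ by $O(M^2)$ boxes $\Theta_X(\{|x|<1/M,\ |y|<1/2\})$. On such a box, the map $\pi=\pi_X\circ\Theta_X^{-1}$ has an image of volume $O(M^{-2})$, and each of its fibers lies in a plaque $L_0$. The pull-back by $\pi$ of the standard holomorphic $2$-form of $\C^2$ is $\alpha+O(1/M)$. If a $2$-form $\widetilde\alpha$ is within $M^{-1/2}$ of $\alpha$, then by \eqref{eq derivative}
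$$f^*\widetilde\alpha=Mc\,\widetilde\alpha(V_1,V_2)\big(\alpha+O(1/M)\big),\qquad|\widetilde\alpha(V_1,V_2)|\gtrsim1.$$
By induction, the real Jacobian of the submersion $\pi\circ f^n$ is at least $(Mc/C)^{2n}$ at every point of $U_1$ where it is defined. The coarea formula, summed over the boxes, gives
$$\Leb(\mathcal E_n)\lesssim(Mc/C)^{-2n}\,2^n(CM^2c^2)^nM^{-a^2n},$$
which is the desired bound.
\epf

\section{Hyperbolic dynamics}

Let
$$\Lambda=\{p\in U_1\,|\,\|D_pf^n\|\geq M^{(1-6a)n}\text{ for all }n\geq0\}.$$
By Proposition \ref{prop growth}, $\Leb(U_1\setminus\Lambda)=O(M^{-a^2})$. By the Borel--Cantelli lemma, the sequence $M^{-(1-6a)n}\|D_pf^n\|$ tends to infinity for almost every $p\in U_1$. If its minimum is attained at $n=i$, then $f^i(p)\in\Lambda$. Together with Lemma \ref{le entrance}, this shows that \emph{almost every orbit in $\Pb^k$ meets $\Lambda$.}

Fix $p\in\Lambda$ and a unit vector $v$ at $p$ with $|dx(v)|\geq1/2$. Put $\rho_n=|D_pf^n(v)|$ and $e_n=D_pf^n(v)/\rho_n$. We claim that
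\begin{equation}\label{eq rho}
\rho_n\geq M^{(1-7a)n},\qquad\rho_{n+1}\leq M^{1+a}\rho_n.
\end{equation}
The second bound is \eqref{eq upper}. For the first, let $v_n$ be a unit vector most expanded by $D_pf^n$. On $v_n^\perp$, the norm of $D_pf^n$ is at most $(CMc)^n/\|D_pf^n\|$. Hence, for $n\geq1$,
$$\sin\angle(v_n,v_{n+1})\leq\frac{CM(CMc)^n}{\|D_pf^n\|\,\|D_pf^{n+1}\|}\leq M^{-n/2}.$$
By \eqref{eq derivative}, $v_1$ makes an angle $O(c/M)$ with the $x$-axis. So $|\langle v,v_n\rangle|\geq1/4$ and $\rho_n\geq\|D_pf^n\|/4$, which proves the claim.

We read $f$ in the charts at $f^n(p)$ and $f^{n+1}(p)$, translated so that these points are the origin. It becomes $h\mapsto A_nh+R_n(h)$, where $A_n$ is the linear part. For $h=(x,y)$, put $|h|_*=M|x|+c|y|$. On the domain $M|x|\leq\delta$, $|y|\leq6$, we deduce from \eqref{eq normal} and \eqref{eq derivative} that
\begin{equation}\label{eq nonlinear}
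|R_n(h)-R_n(h')|\lesssim(|h|_*+|h'|_*)\,|h-h'|_*,\qquad|h|_*\lesssim|A_nh|+c|h|.
\end{equation}

Let $\tau=1/100$. A time $n$ is \textit{hyperbolic} if $\rho_n\geq M^{(1-\tau)(n-i)}\rho_i$ for all $i\leq n$. By \eqref{eq rho} and Pliss's lemma (see \cite{ABV}), these times have lower density at least $(\tau-7a)/(\tau+a)\geq3/4$. Call $n\geq1$ \textit{good} if both $n$ and $n+1$ are hyperbolic. Good times have lower density at least $1/2$. Finally, let $\Theta$ be the chart $\Theta_X$ for $X=(1,1)/\sqrt2$.

\begin{lemma}\label{le unstable}
There is $r_0\in(0,1/10)$, depending only on $k$, with the following property. Let $D=\{|x|<2r_0\}$, let $\ell$ be the line through $p$ tangent to $v$, and let $n$ be good. There are a univalent map $g:D\to\ell$ and a holomorphic map $\sigma$ on $D$, with $|\sigma|\leq1$, such that
$$f^{n+1}(g(x))=\Theta(x,\sigma(x)),\qquad\dist(g(x),p)\leq\frac{C_d}{\rho_n},\qquad|g'(x)|\geq\frac1{C_d\,\rho_n}.$$
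\end{lemma}
\pf For $|\zeta|\leq M^{-4\tau}$, let $(h_j)$ be the orbit of $h_0=\zeta v/\rho_n$. We show by induction that $|h_j|\leq2|\zeta|M^{-(1-\tau)(n-j)}$ for $j\leq n$. If this holds for $i<j$, then $M|h_i|\leq2M^{-3\tau}$, and \eqref{eq nonlinear} gives
$$\Big|h_j-\zeta\frac{\rho_j}{\rho_n}e_j\Big|\lesssim\sum_{i<j}(CM)^{j-i-1}M^2|h_i|^2\lesssim|\zeta|^2M^{2\tau}M^{-2(1-\tau)(n-j)}.$$
This proves the bound for $j$, and shows that $h_n=\zeta e_n+O(M^{2\tau}|\zeta|^2)$. Since $n+1$ is hyperbolic, \eqref{eq derivative} gives $|dx(e_n)|\gtrsim M^{-\tau}$. So the first coordinate of $h_n$ is univalent on $|\zeta|<M^{-4\tau}/2$. The curve $h_n$ therefore contains a graph over $|x|<M^{-1/2}$, and it lies in $U_{1/4}$.

Next, $Q$ has a zero within $O(1/M)$ of any $X\in S$. Indeed, suppose that $Q_X$ has no zero in $|t|<R+1$, for a constant $R$. By \eqref{eq transverse}, the harmonic function $\log|Q_X(t)|$ equals $|t|^2/2+O(1)$ on $|t|\leq R$, and this forces $R\lesssim1$.

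Choose such a zero near the base of $f^n(p)$. Apply \eqref{eq normal} at this zero, with $\Theta$ as target chart. The first coordinate of $\Phi(t,0)$ vanishes at $0$, and its derivative there has modulus $\gtrsim1$ because $Q$ is transverse. Along our graph, the first coordinate of $f$ differs from this function by $O(c)$. It thus has a univalent inverse branch on a disk $|x|<3r_0$ of fixed radius. Composing the inverse branches gives $g$.
\epf

\begin{lemma}\label{le stable}
Each $p\in\Lambda$ lies on a hypersurface $W^s(p)$ which, in the chart centered at $p$, is a holomorphic graph $x=\varphi(y)$ over $|y|<4$, with $|\varphi|\lesssim1/M$. The diameter of $f^n(W^s(p))$ is at most $C_d\,c^{3n/4}$. If two such hypersurfaces meet at a point, they coincide near it.
\end{lemma}
\pf Take $v=(1,0)$. For a sequence $g=(g_n)_{n\geq0}$ in $\C^k$, put $\|g\|=\sup c^{-n-1}|g_n|$. Given $y$ and $g$ with $K=|y|+\|g\|<\infty$, we first find a bounded solution of
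$$h_{n+1}=A_nh_n+g_n,\qquad h_0\in\C\times\{y\}.$$
There is at most one, since $\rho_n\to\infty$. Write $h_n=u_ne_n+s_n$ with $s_n\perp e_n$. By \eqref{eq upper} and \eqref{eq rho}, the map from $\C^k/\C e_i$ to $\C^k/\C e_n$ induced by $A_{n-1}\cdots A_i$ has norm at most $(CMc)^{n-i}\rho_i/\rho_n\leq c^{n-i}M^{8an}$. So $s_n$ is determined by $s_0=(0,y)$, and $|s_n|\leq(n+1)(M^{8a}c)^nK$. We then take
$$u_n=-\sum_{i\geq n}\frac{\rho_n}{\rho_{i+1}}\langle A_is_i+g_i,e_{i+1}\rangle.$$
As $\rho_n/\rho_{i+1}\leq M^{n-i-1+8a(i+1)}$, we obtain $|h_n|\lesssim M^{8a}(M^{17a}c)^nK$. By \eqref{eq nonlinear}, $|h_n|_*\lesssim|h_{n+1}|+|g_n|+c|h_n|$. Since $M^{26a}\leq c^{-1/4}$, it follows that
$$|h_n|_*\leq c^{3(n+1)/4}K.$$
The solution is $\C$-linear in $(y,g)$. By \eqref{eq nonlinear}, for $|y|<4$ the map $g\mapsto(R_n(h_n))_n$ sends the ball $\|g\|\leq1$ into itself and is $O(\sqrt c)$-Lipschitz there. Its fixed point depends holomorphically on $y$, and the corresponding $(h_n)$ is an orbit of $f$. The points $h_0$ form $W^s(p)$.

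Let $q\in W^s(p)\cap W^s(p')$, and let $q'\in W^s(p')$ tend to $q$. By Cauchy's estimates, $\sup_nc^{-3n/4}\dist(f^n(q),f^n(q'))$ tends to $0$. So for $q'$ close to $q$, the orbit of $q'$, read along that of $p$, satisfies $|h_n|_*\leq6c^{3(n+1)/4}$. Then $(R_n(h_n))_n$ is a fixed point of norm at most $1$, and $q'\in W^s(p)$.
\epf

Consider the points $p\in\Lambda$ with $|x|<r_0/2$ in the chart $\Theta$. In this chart, each $W^s(p)$ contains a graph $x=\varphi(y)$ over $|y|<2$ passing through $p$, with $|\varphi|\leq3r_0/4$. Take the closure of this family of graphs for local uniform convergence. By Lemma \ref{le stable} and Hurwitz's theorem, distinct members are disjoint, and two points of the same member have asymptotic orbits. We write the members as $x=\varphi_\zeta(y)$, where $\zeta=\varphi_\zeta(0)$ ranges over a compact set $E\subset D$.

Let $\sigma$ be a holomorphic map on $D$ with $|\sigma|\leq3/2$. For $\zeta\in E$, the map $\varphi_\zeta\circ\sigma$ sends $D$ compactly into itself. Denote its unique fixed point by $\mathrm{hol}_\sigma(\zeta)$.

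\begin{lemma}\label{le holonomy}
For every Borel set $B\subset E$,
$$\Leb(B)^7\lesssim\Leb(\mathrm{hol}_\sigma(B))\lesssim\Leb(B)^{1/7}.$$
Moreover, $\Leb(E)>0$.
\end{lemma}
\pf As the graphs are disjoint, $(s,\zeta)\mapsto\mathrm{hol}_{s\sigma}(\zeta)$ is a holomorphic motion of $E$ over $|s|<4/3$. Extend it by the identity on $|x|\geq r_0$. By \cite{MSS} and \cite{Sl}, it extends to a motion of the sphere, whose value at $s=1$ is $7$-quasi-conformal. By Astala's theorem \cite{As}, a $K$-quasi-conformal map equal to the identity outside a fixed disk sends a subset of this disk of area $t$ to a set of area $O(t^{1/K})$. We apply this to our map and to its inverse.

If $E$ were null, taking $\sigma$ constant and using Fubini's theorem would show that $\Lambda\cap\{|x|<r_0/2\}$ is null. This is impossible for large $d$, since $r_0$ does not depend on $d$ and $\Leb(U_1\setminus\Lambda)=O(M^{-a^2})$.
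\epf

\section{Basin of the attractor}

Call a Borel set $A\subset\Pb^k$ \textit{saturated} if $f^{-1}(A)=A$ and if $A$ contains every point whose orbit is asymptotic to that of a point of $A$. Its complement is then saturated too. Let $E_A$ be the set of $\zeta\in E$ whose graph is contained in $A$. The other graphs are disjoint from $A$.

\begin{lemma}\label{le zero one}
If $A$ is saturated and $\Leb(A)>0$, then $E\setminus E_A$ is null. Consequently, a saturated set has zero or full measure.
\end{lemma}
\pf Almost every orbit meets $\Lambda$, so $\Leb(A\cap\Lambda)>0$. In a region $\Theta_X(\{|x|<1/10\})\cap U_1$, the lines $\{y=\text{const}\}$ have unit tangent vectors with $|dx(v)|\geq1/2$. By Fubini's theorem, one such line $\ell$ meets $A\cap\Lambda$ in a set of positive area. Let $p$ be a density point of this set which belongs to it.

Apply Lemma \ref{le unstable} at good times $n\to\infty$. The area of $\{x\in D\,|\,g(x)\notin A\}$ tends to $0$. This set equals $\{x\in D\,|\,\Theta(x,\sigma(x))\notin A\}$, so it contains $\mathrm{hol}_\sigma(E\setminus E_A)$. By Lemma \ref{le holonomy}, $E\setminus E_A$ is null. If the complement of $A$ also had positive measure, then $E_A$ would be null as well, contradicting $\Leb(E)>0$.
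\epf

\noindent\textit{Proof of Theorem \ref{th main}}. Let $\mathcal R$ be the set of points $p$ whose empirical measures converge to an ergodic measure $\nu_p$, and such that $\dist(f^n(p),\supp\nu_p)\to0$. It is a saturated Borel set. We show that it has full measure.

As above, choose a line $\ell$ and a set $\Lambda'\subset\Lambda\cap\ell$ of positive area on which Lemma \ref{le unstable} applies. Let $\mu_0$ be the area measure on $\ell$, and let $\Lambda_n\subset\Lambda'$ be the set of points for which $n$ is good. Let $\mathcal S$ be the compact space of holomorphic maps $\sigma$ on $D$ with $|\sigma|\leq1$. Denote by $\mu_\sigma$ the image of the area of $D$ by $x\mapsto\Theta(x,\sigma(x))$. It depends continuously on $\sigma$.

By Vitali's lemma, among the disks of $\ell$ with center $p\in\Lambda_n$ and radius $C_d/\rho_n(p)$, we can choose disjoint ones of total area $\gtrsim\mu_0(\Lambda_n)$. Lemma \ref{le unstable} then gives
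$$f^{n+1}_*\mu_0\geq\int\mu_\sigma\,d\theta_n(\sigma),$$
where $\theta_n$ is a measure on $\mathcal S$ whose mass lies between $\mu_0(\Lambda_n)/C_d$ and $C_d$. Take Ces\`aro means and pass to a limit. Since good times have lower density at least $1/2$, we obtain a finite invariant measure $\mu\geq\int\mu_\sigma\,d\theta$ with $\theta\neq0$.

By Birkhoff's theorem and the ergodic decomposition, $\mu$ is carried by $\mathcal R$. So the same is true of some $\mu_\sigma$, and Lemma \ref{le holonomy} shows that $E\setminus E_{\mathcal R}$ is null. Hence $E_{\mathcal R}$ has positive area. By Lemma \ref{le zero one}, the complement of $\mathcal R$ is null.

For a continuous function $\phi$ and a real number $t$, the set $\{p\in\mathcal R\,|\,\int\phi\,d\nu_p\leq t\}$ is saturated. Applying Lemma \ref{le zero one} to a countable dense family of pairs $(\phi,t)$, we see that $\nu_p$ is almost everywhere equal to a single ergodic measure $\nu$. Its support is invariant and contains a dense orbit. This proves i).

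Choose $p\in\Lambda\cap\mathcal R$ with $\nu_p=\nu$. By subadditivity, for every $j\geq1$,
$$\frac1j\int\log\|Df^j\|\,d\nu\geq\limsup_{n\to\infty}\frac1n\log\|D_pf^n\|\geq(1-6a)\log M.$$
So $\chi_1\geq(1-6a)\log M\geq0.49\log d$. By \eqref{eq upper}, $\chi_1+\chi_2\leq\log(CMc)$, and therefore $\chi_2\leq(6a-\gamma)\log M+O(1)<0$.

For the entropy, we use a theorem of Burguet \cite{Bur}. For a $C^\infty$ map of a compact manifold and Lebesgue almost every $p$, some limit of the empirical measures of $p$ has entropy at least the upper exponential growth rate of each real exterior power of $D_pf^n$. The second real exterior power has norm $\|D_pf^n\|^2$. Taking a typical $p\in\Lambda$, we find that the entropy of $\nu$ is at least $(1-6a)\log d\geq0.98\log d$.
\epf

\begin{remark}
For a very general endomorphism, every infinite orbit is Zariski dense \cite{Fa}. So for very general $f\in\Omega$, the attractor lies in no proper subvariety. The assumption $k\geq3$ is essential to our method: the critical set meets every curve, and the kernel of $Df$ must be kept away from the $2$-planes whose area is expanded. We do not know whether Theorem \ref{th main} holds in $\Pb^2$, nor whether an elliptic curve can be a global attractor of an endomorphism of $\Pb^2$.
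\end{remark}

\end{document}
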